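\documentclass[a4paper,10pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\fB}{\mathfrak{B}}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\len}{len}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}

\begin{document}
\title{Simultaneous zeros of many Cubic \\ and Quadratic forms}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

Let $K$ be a finite extension of $\Q_p$, and let
\[ F_1,\ldots,F_r,\ G_1,\ldots,G_s \in K[x_1,\ldots,x_n] \]
be $r$ cubic and $s$ quadratic forms. Artin's conjecture \cite[Preface]{Art} predicts a non-trivial common zero as soon as $n>9r+4s$. Norm forms of division algebras in disjoint sets of variables show that no smaller bound is possible.

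The prediction is correct for $\Q_p$ when $p$ is large in terms of $r$ and $s$, by the theorem of Ax \& Kochen \cite{AK}. Zahid \cite{Zah} proved it for $r=s=1$ when the residue field has more than $293$ elements, and Heath-Brown \cite{HB} for $r=0$ when it has at least $(2s)^s$ elements. Much less is known when the field is fixed and the number of forms grows. For quadratic forms the bounds of Leep \cite{Lee} and Martin \cite{Mar} have order $s^2$. For cubic forms over $\Q_p$, Schmidt \cite{Sch82} obtained a bound of order $r^3$. This was recently lowered to order $r^2$ by Dietmann \cite{Die} for $p\ge5$, and to $30r^2$ for every $p$ by Dietmann \& Wooley \cite{DW}. We shall show that the true exponent is $1$.

\begin{theorem}\label{main}
For each $\varepsilon>0$ there is a constant $C(\varepsilon)$, depending on $\varepsilon$ alone, with the following property. Let $p$ be any prime and let $[K:\Q_p]=D$. Then any $r$ cubic and $s$ quadratic forms over $K$ in
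\[ n\ge C(\varepsilon)D^{\varepsilon}(r+s)^{1+\varepsilon} \]
variables have a non-trivial common zero over $K$.
\end{theorem}

Thus Artin's conjecture gives the right order of growth for these systems, up to a factor $(r+s)^{o(1)}$, and for the fields $\Q_p$ it does so uniformly in $p$. The prime $2$ is included, although the conjecture itself fails there: Li has found three cubic forms over $\Q_2$ in $28$ variables with no non-trivial zero (see \cite[\S1]{DW}). We have not been able to remove the $\varepsilon$, nor to treat forms of higher degree.

The quadratic bounds of \cite{Die,DW} have a natural source. The minimization procedure of Schmidt \cite{Sch80} produces a system in which every non-zero combination of the cubic forms has $h$-invariant at least $n/3r$ modulo $p$. There are $p^r$ combinations, so that one needs $n/3r$ to have order $r$. When $n$ is close to $r$, combinations of small rank are unavoidable, and we have to count them instead. Linear substitutions are then no longer enough. For example, every combination of the forms $F_i=\sum_{j\le h}\ell_{ij}Q_j$ has $h$-invariant at most $h$, and the economical way to make them all vanish is to make the quadratic forms $Q_j$ vanish.

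Our proof therefore runs as follows. In \S3 we show that a space containing many forms of small rank has a subspace which can be made to vanish by imposing few linear and quadratic conditions. In \S4 we enlarge the minimization of Schmidt and Zahid so that it may impose such conditions. In \S5 we show that the resulting system is equidistributed modulo $p^3$, and we find a zero to which Hensel's Lemma applies.

Several ideas are borrowed. The passage to sums and fibres of random variables in \S3 comes from Ar\i kan \cite{Ari} and from Gowers, Green, Manners \& Tao \cite{GGMT}. The replacement of forms of small rank by forms of lower degree is the regularization of Green \& Tao \cite{GT}, and ranks relative to such forms were studied by Lampert \& Ziegler \cite{LZ}. Our use of integer-valued polynomials at the primes $2$ and $3$ parallels the non-classical polynomials of Tao \& Ziegler \cite{TZ}.

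\section{Some preliminaries}

Let $E$ be a vector space of finite dimension over $\F_p$. The $h$-invariant $h(\cM)$ of a space $\cM$ of bilinear forms on $E$ is the least codimension of a subspace $U$ such that every member of $\cM$ vanishes on $U\times U$. We call $\cM$ \emph{$W$-stable} if $h(\cM')\ge W\dim\cM'$ for every subspace $\cM'$ of $\cM$.

\begin{lemma}\label{syz}
Let $\cM$ be $6$-stable and let $U\subset E$ have codimension $c$. Suppose that linear maps $\mu_1,\mu_2,\mu_3:U\to\cM$ satisfy
\[ \mu_1(x)(y,z)+\mu_2(y)(x,z)+\mu_3(z)(x,y)=0\qquad(x,y,z\in U). \]
Then their common kernel $U'$ has codimension at most $2c$ in $E$.
\end{lemma}

\begin{proof}
Put $c'=\codim U'$. Each space $\mu_i(U)$ vanishes on $U'\times U'$, and so has dimension at most $c'/6$. Hence $c'\le c+c'/2$.
\end{proof}

Let $\cB$ be a space of symmetric bilinear forms on $E$. A linear map $\mu:U\to\cB$ defines a symmetric trilinear form
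\[ [\mu](x,y,z)=\mu(x)(y,z)+\mu(y)(x,z)+\mu(z)(x,y) \]
on $U$. We say that a symmetric trilinear form $T$ \emph{vanishes on $(U,\cB)$} if $T|_U=[\mu]$ for some such $\mu$. Its \emph{relative rank} $\rk_\cB T$ is the least codimension of a subspace $U$ for which this happens.

Now let $\lambda\mapsto T_\lambda$ be a linear map from a space $\Lambda$ to the symmetric trilinear forms on $E$. For a subspace $\Lambda'$ we define $h_\cB(\Lambda')$ to be the least value of
\[ \codim U+\dim(\cB'/\cB) \]
over all $U\subset E$ and all spaces $\cB'\supset\cB$ of symmetric bilinear forms such that $T_\lambda$ vanishes on $(U,\cB')$ for every $\lambda\in\Lambda'$.

The next theorem converts lower bounds for these invariants into upper bounds for the number of forms of small rank. It plays the part that the bound for the number of small cuts \cite{KS} plays for graphs.

\begin{theorem}\label{count}
Let $0<\varepsilon<1$, let $R$ be sufficiently large in terms of $\varepsilon$, let $1\le H\le R$, and put $W=HR^{6\varepsilon}$. Then the following hold for every real $g\ge0$.
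\begin{itemize}
\item[(i)] A $W$-stable space of bilinear forms of dimension at most $R$ has at most $p^{g/H}$ members of rank at most $g$.
\item[(ii)] Suppose that $\cB$ is $W$-stable, that $\dim\Lambda\le R$, and that $h_\cB(\Lambda')\ge W\dim\Lambda'$ for every subspace $\Lambda'$. Then $\rk_\cB T_\lambda\le g$ for at most $p^{g/H}$ elements $\lambda\in\Lambda$.
\end{itemize}
\end{theorem}

We shall quote one result on trilinear forms, namely that slice rank is at most five times analytic rank. It is due in this form to Moshkovitz \& Zhu \cite{MZ}; see also \cite[\S4.2]{DW}.

\begin{lemma}\label{slice}
Let $T$ be a trilinear form on $E$, and suppose that $T(x,\cdot,z)=0$ for a proportion at least $p^{-g}$ of the pairs $(x,z)$. Then $T$ vanishes on $U\times U\times U$ for some subspace $U$ of codimension at most $5g$.
\end{lemma}

All implied constants are absolute. We write $\E$ for an average, $\Ent$ for entropy to the base $p$, and $\len X=\log_p|X|$ for the length of a finite abelian $p$-group.

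\section{Proof of Theorem \ref{count}}

A random element of $\Lambda$ has entropy at most $R$, so that sums of independent copies of it must eventually coincide in many ways. We first make this precise, and then show that such coincidences lower the rank. Put
\[ \omega=1/\log_2(2R),\qquad t=\lceil R^{\varepsilon}\rceil. \]

\begin{lemma}\label{double}
Let $\lambda$ be a random element of $\Lambda$ with $\Ent\lambda\ge1/R$. For some $j\ge0$, the sum $\lambda'$ of $2^j$ independent copies of $\lambda$ satisfies
\[ \Ent\lambda'\ge e^{-4}2^j\Ent\lambda\quad\mbox{and}\quad
\Ent(\lambda_1'\mid\lambda_1'+\lambda_2')\ge\omega\Ent\lambda', \]
where $\lambda_1',\lambda_2'$ are independent copies of $\lambda'$.
\end{lemma}

\begin{proof}
The conditional entropy equals $2\Ent\lambda'-\Ent(\lambda_1'+\lambda_2')$. As long as the second inequality fails, increasing $j$ by one therefore multiplies the entropy by more than $2-\omega\ge3/2$. This can happen at most $4/\omega$ times, and $(1-\omega/2)^{4/\omega}\ge e^{-4}$.
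\end{proof}

We begin with part (ii). A \emph{base} is a pair $(U_0,\cB')$ with $U_0\subset E$ and $\cB'\supset\cB$. It is \emph{refined} by shrinking $U_0$ and enlarging $\cB'$, and the \emph{cost} of a refinement is the total change in their dimensions.

For $1\le m\le4$, a \emph{presentation of order $m$} of $\lambda$ consists of subspaces $U\subset Y\subset U_0$ and a form $S=T_\lambda|_{U_0}-[\mu]$, with $\mu:U_0\to\cB'$ linear, such that
\[ S(x,y,z)=0\ \mbox{ whenever $x,y,z\in Y$ and at least $4-m$ of them lie in $U$.} \]
When $m=1$ we take $Y=U_0$. The codimensions of $Y$ and $U$ in $U_0$ will be called the \emph{error} and the \emph{size}. Presentations may be added, by intersecting the subspaces and adding the forms, and the error and size are then subadditive. They restrict to any refinement of the base with no increase in error or size. A presentation of order $4$ and error $a$ gives one of order $1$ and size $a$.

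\begin{lemma}\label{collide}
Suppose that the space of restrictions of $\cB'$ to $U_0$ is $t^2$-stable. Let $\lambda$ be a random element with a random presentation of order $m\le3$, of mean error $a$ and mean size $b$. Let $\lambda_1,\lambda_2$ be independent copies of $\lambda$. Then there is a random variable $\Theta$ with
\[ \Ent(\lambda_1\mid\Theta)=\Ent(\lambda_1\mid\lambda_1+\lambda_2), \]
a refinement of the base determined by $\Theta$, and a random presentation of $\lambda_1$ of order $m+1$ over the new base. The mean error, size and cost are respectively
\[ \begin{array}{llll}
O(b/t),&O(tb),&O(tb)&\mbox{if }m=1,\\
O(a+b/t^2),&O(b),&O(t^2b)&\mbox{if }m=2,3.
\end{array} \]
\end{lemma}

\begin{proof}
Every copy of $\lambda$ is understood to carry its presentation. Let $(\lambda_3,\lambda_4)$ be a copy of $(\lambda_1,\lambda_2)$ with the same sum, independent of it given that sum. Write $(U_i,Y_i,S_i)$ for the four presentations, and put $U_*=\bigcap_{i=1}^4U_i$ and $Y_*=\bigcap_{i=1}^4Y_i$. Then
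\begin{equation}\label{four}
S_1+S_2-S_3-S_4=[\mu]
\end{equation}
for a linear map $\mu$ from $U_0$ to the restrictions of $\cB'$. This form vanishes on $U_*$. By Lemma \ref{syz}, the space $J=U_*\cap\ker\mu$ has mean codimension at most $8b$ in $U_0$.

\medskip
\textbf{Case (a): $m=1$.} Let $\mathcal Q$ be the space of forms $S_2(w,\cdot,\cdot)$ with $w$ in a complement of $U_2$ in $U_0$, a basis of which we extend to symmetric forms on $E$. Its mean dimension is at most $b$. By (\ref{four}),
\begin{equation}\label{inQ}
S_1(w,\cdot,\cdot)|_J\in(\cB'+\mathcal Q)|_J\qquad(w\in U_3\cap U_4).
\end{equation}
Keeping $\lambda_1$ and its presentation fixed, repeat the choice of $\lambda_2,\lambda_3,\lambda_4$ independently $t$ times, and mark the $j$th choice by a superscript. Put
\[ J_j=U_1\cap J^{(1)}\cap\cdots\cap J^{(j)},\quad
\cB_j=\cB'+\mathcal Q^{(1)}+\cdots+\mathcal Q^{(j)},\quad
V_j=U_3^{(j)}\cap U_4^{(j)}. \]
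Let $\Phi_j$ and $\Psi_j$ be the linear maps sending $w\in U_0$ to the class of $S_1(w,\cdot,\cdot)|_{J_j}$ modulo the restrictions of $\cB_j$ and of $\cB_{j-1}$ respectively. Then $\rank\Phi_0$ is at most the codimension of $U_1$ in $U_0$, and $\rank\Psi_j\le\rank\Phi_{j-1}$. By (\ref{inQ}) we also have
\[ \rank\Phi_j\le\rank\Psi_j-\dim\Psi_j(V_j). \]
Hence there is a $j\le t$ for which $\dim\Psi_j(V_j)$ has mean at most $b/t$.

Let $\Theta$ consist of $\lambda_2^{(1)},\ldots,\lambda_2^{(j-1)},\lambda_3^{(j)},\lambda_4^{(j)}$. The law of $\lambda_1$ given $\Theta$ is its law given $\lambda_1+\lambda_2^{(j)}$. Take $(V_j,\cB_{j-1})$ as the new base, and put $Y=V_j\cap\ker\Psi_j$ and $U=Y\cap J_j$. Since $S_1$ vanishes on $J_j$, there is a linear map $\mu':V_j\to\cB_{j-1}$, zero on $U$, such that $\mu'(w)$ agrees with $S_1(w,\cdot,\cdot)$ on $J_j$ for all $w\in Y$. Then $S_1-[\mu']$ vanishes on $Y\times U\times U$. This is a presentation of order $2$ with the stated bounds.

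\medskip
\textbf{Case (b): $m=2$ or $3$.} Now (\ref{four}) vanishes on $Y_*\times J\times J$, so that $\mu(Y_*)$ vanishes on $J\times J$. By stability its mean dimension is at most $8b/t^2$.

Take further independent copies of $\lambda$, and let $N_j$ be the intersection of the spaces $U$ belonging to the first $j$ of them, with $N_0=U_0$. Let $u_j$ be the mean codimension of $U_1\cap N_j$ in $N_j$. Then $u_0=b$, and $u_j-u_{j+1}$ is the mean codimension of $(U_1\cap N_j)+(U_2\cap N_j)$ in $N_j$. Choose $j<t^2$ for which this is at most $b/t^2$. Put
\[ Y'=Y_*\cap\ker\mu\cap N_j,\qquad Y''=(U_1\cap Y')+(U_2\cap Y'). \]
Both spaces have mean codimension $O(a+b/t^2)$ in $N_j$.

Let $w\in Y'\cap U_3\cap U_4$ and $z\in Y'$, with $z\in U_*$ if $m=2$. Then $S_3(w,\cdot,z)$ and $S_4(w,\cdot,z)$ vanish on $Y'$, and so (\ref{four}) gives $S_1(w,\cdot,z)=-S_2(w,\cdot,z)$ there. The left side vanishes on $U_1\cap Y'$ and the right side on $U_2\cap Y'$. Both therefore vanish on $Y''$.

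Let $\Theta$ consist of $\lambda_3,\lambda_4$ and the $j$ further copies, and take the base $(N_j\cap U_3\cap U_4,\cB')$. The spaces $Y=Y''\cap U_3\cap U_4$ and $U=Y\cap U_1\cap U_2$, with the form $S_1$, give the required presentation.
\end{proof}

\begin{proof}[Proof of Theorem \ref{count}]
Suppose that (ii) fails, and let $\lambda$ be uniformly distributed on the set where $\rk_\cB T_\lambda\le g$. This set is closed under scalar multiplication, so that $\Ent\lambda\ge\max(1,g/H)$. Over the base $(E,\cB)$, the element $\lambda$ has a presentation of order $1$ and size at most $H\Ent\lambda$.

We change the base and the random element in rounds, each consisting of three operations.

First let $N(U)$ denote the space of members of $\cB'$ which vanish on $U\times U$. Replace $U_0$ by a subspace $U$ maximising $t^2\dim N(U)-\codim U$. This makes the restriction of $\cB'$ a $t^2$-stable space, at a cost of at most $t^2$ times the increase in $\dim N(U_0)$. We leave this cost out of account until the end.

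Secondly replace $\lambda$ by the sum given by Lemma \ref{double}, adding the presentations. This does not lower the entropy.

Thirdly apply Lemma \ref{collide} and condition on a value $\theta$ of $\Theta$, chosen as follows. Put $\sigma=\omega\Ent\lambda$. Let $a_1,a_2,a_3$ be positive upper bounds for the means of the new error, the new size and the total cost so far, and let $a_i(\theta)$ be the conditional means. By averaging there is a $\theta$ with
\[ \Ent(\lambda_1\mid\Theta=\theta)\ge\frac{\sigma}{2}+\frac{\sigma}{6}\sum_{i=1}^3\frac{a_i(\theta)}{a_i}. \]

Suppose that the mean error, the mean size and the total cost are at most $\alpha$, $\beta$ and $\gamma$ times the entropy. One round multiplies the entropy by at least $\omega/2$. For some $\kappa=O(1/\omega)$ with $\kappa\ge1$, it allows us to replace $(\alpha,\beta,\gamma)$ by
\[ \kappa\,(\beta/t,\ t\beta,\ \gamma+t\beta)\quad(m=1),\qquad
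\kappa\,(\alpha+\beta/t^2,\ \beta,\ \gamma+t^2\beta)\quad(m=2,3). \]
Three rounds lead from order $1$ to order $4$, and so back to order $1$, with $\beta$ and $\gamma$ replaced by $3\kappa^3\beta/t$ and $3\kappa^3(\gamma+t^3\beta)$.

Starting from $\beta=H$ and $\gamma=0$, we perform $3k$ rounds, where $k=\lceil10/\varepsilon\rceil$. As $R$ is large, the entropy never falls below $(\omega/2)^{3k}\ge1/R$, and $3\kappa^3\le t^{1/2}$. The final mean size is at most $t^{-k/2}HR\le R^{-3}$. Thus, with probability at least $1-R^{-3}$, the final $\lambda$ lies in the space $\Lambda'$ of elements whose forms vanish on the final base $(U_0,\cB')$. It follows that
\[ \dim\Lambda'\ge\Ent\lambda-2R^{-2}\ge\tfrac12\Ent\lambda>0. \]

The cost $c$ which we have counted is at most $k(3\kappa^3)^kt^3H\Ent\lambda$. Let $c'$ be the cost which we left out. Since $N(U_0)$ grows under refinement, and $\cB$ is $2t^2$-stable, we have
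\[ c'\le t^2\dim N(U_0)\le t^2c+\tfrac12(c+c'). \]
Hence $h_\cB(\Lambda')\le c+c'\le4t^2c<W\dim\Lambda'$ for large $R$. This contradiction proves (ii).

For (i), a base is simply a subspace $U_0$. A presentation of a bilinear form $m$ is a subspace $U\subset U_0$ contained in both the left and the right kernel of $m|_{U_0}$. A form of rank at most $g$ has one of size at most $2g$. Choose $N_j$ as in Case (b) above. If $m_1+m_2=m_3+m_4$ and $w\in N_j\cap U_3\cap U_4$, then $m_1(w,\cdot)=-m_2(w,\cdot)$ vanishes on $Y''=(U_1\cap N_j)+(U_2\cap N_j)$, and so does $m_1(\cdot,w)$. Thus $Y''\cap U_3\cap U_4$ presents $m_1$ over $N_j\cap U_3\cap U_4$, with mean size at most $b/t^2$ and mean cost $O(t^2b)$. The same iteration, without the first operation, now gives a subspace $\cM'\ne0$ with $h(\cM')<W\dim\cM'$.
\end{proof}

\section{Preliminaries for Cubic and Quadratic forms}

Let $H\ge2$ be an absolute constant, to be fixed in \S5. Let $\varepsilon>0$ be small, let $n$ be large in terms of $\varepsilon$, and put $R=n^2$ and $W=HR^{6\varepsilon}$. We shall prove that over $\Q_p$ a non-trivial zero exists whenever
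\begin{equation}\label{nbig}
n>60W^2(r+s).
\end{equation}
As $W^2=H^2n^{24\varepsilon}$, this gives Theorem \ref{main} for $\Q_p$ on renaming $\varepsilon$. The general case follows by choosing a basis of $K$ over $\Q_p$, which produces $Dr$ cubic and $Ds$ quadratic forms in $Dn$ variables. We may therefore suppose that the $F_i$ and $G_j$ have coefficients in $\Z_p$.

For a polynomial $f$ of degree at most $e$ we write $d^ef$ for its $e$-fold difference, which is a symmetric $e$-linear form. The polynomials of degree at most $3$ which are integer-valued (that is, $\Z_p$-valued) on a lattice $L$ are spanned over $\Z_p$ by products of binomial coefficients in the coordinates. Inspection of these products gives three facts.
\begin{itemize}
\item[(P1)] Their coefficients lie in $p^{-1}\Z_p$.
\item[(P2)] Every symmetric trilinear form $L^3\to\Z_p$ is $d^3f$ for such an $f$ with $f(0)=0$.
\item[(P3)] The function $x\mapsto p\nabla f(x)\bmod p$ is affine.
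\end{itemize}
Let $I_2(L)$ be the module of quadratic forms which are integer-valued on $L$. Let $I_3(L)$ be the module of integer-valued polynomials of degree at most $3$ with no constant or linear term. By (P3), each $f\in I_3(L)$ defines a bilinear form
\[ m_f(w,x)=p\nabla f(x)\cdot w \bmod p \]
on $L/pL$, which we call its \emph{defect}. It is zero unless $p=2$.

Fix a positive integer $N$. Let $L\subset\Z_p^n$ be a lattice of full rank, with dual $L^*$. Let $A$ be a lattice of quadratic forms containing $I_2(L)$ and all the forms $p^{-N}G_j$. Put
\[ A^+=I_3(L)+L^*A+A,\qquad C=A^++\sum_i\Z_p\,p^{-N}F_i. \]
If $x\in L$ and every member of $A$ is integral at $x$, then so is every member of $A^+$. A \emph{model} is a triple $(L,A,\cM)$, where $\cM$ is a space of bilinear forms on $L/pL$, closed under transposition, such that
\begin{itemize}
\item[(M1)] if $z\in A$ and $pz\in I_2(L)$, then $d^2(pz)\bmod p$ lies in $\cM$;
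\item[(M2)] if $c\in C$ and $pc\in A^+$, then $pc\in f+L^*A+A$ for some $f\in I_3(L)$ with $m_f\in\cM$.
\end{itemize}
Its \emph{weight} is
\[ \len(\Z_p^n/L)+W\dim\cM+2W\len(A/I_2(L))+20W^2\len(C/A^+). \]
A model of least weight is called \emph{reduced}, and from now on we fix one. Compare it with the model in which $L=\Z_p^n$, the lattice $A$ is as small as possible, and $\cM$ contains every bilinear form. This gives
\begin{equation}\label{index}
\len(\Z_p^n/L)\le Wn^2+20W^2(r+s)N.
\end{equation}

\begin{lemma}\label{move}
Let $L'\subset L$ and $A^\sharp\supset A$ be lattices, and put $b=\len(A^\sharp/A)$. Let $A'=A^\sharp+I_2(L')$, and form $A'^+$ and $C'$ from $L'$ and $A'$. Let $\alpha$ and $\beta$ be the lengths of the kernels of the surjections
\[ A^\sharp/I_2(L)\to A'/I_2(L'),\qquad C/A^+\to C'/A'^+, \]
and let $\kappa$ be the dimension of the space of members of $\cM$ vanishing on $L'\times L'$. Then
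\[ W\kappa+W\alpha+(20W^2-2W)\beta\le\len(L/L')+3Wb. \]
\end{lemma}

\begin{proof}
Conditions (M1) and (M2) need only be checked on generators for the subgroups of $A/I_2(L)$ and $C/A^+$ annihilated by $p$. An element which satisfies them for $L$ continues to do so for $L'$, with $\cM$ replaced by the space it induces on $L'/pL'$.

For finite abelian $p$-groups $Y\subset X$, the group $(X/Y)[p]$ is generated by the image of $X[p]$ and at most $\len Y$ further elements. There are thus at most $b+\alpha$ new generators to consider in (M1), and at most $\beta$ in (M2). On adjoining the corresponding forms and their transposes we obtain a model $(L',A',\cM')$ with
\[ \dim\cM'\le\dim\cM-\kappa+b+\alpha+2\beta. \]
Its weight is no smaller than that of $(L,A,\cM)$, and the lemma follows.
\end{proof}

We next write down equations for the model. Decompose $A/I_2(L)$ as a direct sum of non-trivial cyclic groups, with generators $z_1,\ldots,z_m$ of orders $p^{a_j}$, and put $q_j=p^{a_j}z_j$. Likewise decompose $C/A^+$, with generators $c_1,\ldots,c_{r'}$ of orders $p^{b_i}$, where $r'\le r$. By (M2) we may write
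\[ p^{b_i}c_i=f_i+\sum_j(\ell_{ij}+e_{ij})z_j, \]
with $f_i\in I_3(L)$, $m_{f_i}\in\cM$, $\ell_{ij}\in L^*$ and $e_{ij}\in\Z_p$.

Choose an integer $M>2(Wr+1)^2$. For $j\le m$ let $Z_j(u)$ be a sum of $M$ products of pairs of new variables, all $2mM$ variables being distinct. For $v=(x,u)\in L\oplus\Z_p^{2mM}$ put
\begin{equation}\label{sys}
\rho_j(v)=q_j(x)-p^{a_j}Z_j(u),\qquad
\phi_i(v)=f_i(x)+\sum_j(\ell_{ij}(x)+e_{ij})Z_j(u).
\end{equation}
At a common zero of these polynomials we have $z_j(x)=Z_j(u)\in\Z_p$ and $c_i(x)=0$. Hence every member of $C$ is integral at $x$, and in particular
\begin{equation}\label{cong}
F_i(x)\equiv G_j(x)\equiv0\pmod{p^N}\quad\mbox{for all $i$ and $j$.}
\end{equation}

Let $E=E_1\oplus E_2$ be the reduction modulo $p$ of the lattice of vectors $(x,u)$, and regard $\cM$ as a space of forms on $E$. Let $B_j$ and $T_i$ be the reductions of $d^2\rho_j$ and $d^3\phi_i$. Write $\cB$ for the span of the $B_j$, which lies in $\cM$ by (M1), and put $T_\lambda=\sum\lambda_iT_i$.

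\begin{lemma}\label{reduced}
The space $\cM$ is $W$-stable, the forms $B_j$ are linearly independent, and $h_\cB(\Lambda')\ge W\dim\Lambda'$ for every subspace $\Lambda'\subset\F_p^{r'}$.
\end{lemma}

\begin{proof}
For the first claim apply Lemma \ref{move} with $b=0$, taking $L'$ to be the inverse image of a subspace of $E_1$.

If the $B_j$ are dependent, some $z\in A\setminus I_2(L)$ has $pz\in I_2(L)$ and $d^2(pz)\equiv0\pmod p$. Then $pz$ is additive modulo $p$, and so $z\in I_2(L')$ for a sublattice of index at most $p$. Lemma \ref{move} gives $W\le1$, which is false.

Finally let $k=\dim\Lambda'$, and suppose that the forms of $\Lambda'$ vanish on $(U,\cB')$, where $c=\codim U+\dim(\cB'/\cB)<Wk$. Let $\cB'$ be spanned by $\cB$ and $Q_1,\ldots,Q_c$. Put $U_i=U\cap E_i$, and let $L_1\subset L$ be the inverse image of $U_1$. We use the subscript $\lambda$ for linear combinations over $i$.

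For $\lambda\in\Lambda'$ and $x\in U_1$, the restriction of $T_\lambda(x,\cdot,\cdot)$ to $U_2$ is $\sum_j\ell_{\lambda j}(x)d^2Z_j$. The members of $\cB$ vanish when either argument lies in $E_2$. This restriction therefore differs from a combination of the $Q_a$ by a form of rank at most $2c$. If $c+1$ of the vectors $(\ell_{\lambda j}(x))_j$ were independent, some non-trivial combination of the $d^2Z_j$ would have rank at most $2c(c+1)+2c<2M$, which is impossible. So these vectors span a space of dimension at most $c$. Lift a basis of it to $\Z_p^m$, and let $z^{(1)},z^{(2)},\ldots\in A$ be the corresponding combinations of the $z_j$.

Choose quadratic forms $P_a\in\frac12I_2(L)$ for which $d^2P_a$ is integral and reduces to $Q_a|_{E_1}$. Adjoin all the $z^{(a)}/p$ and $P_a/p$ to $A$, obtaining a lattice $A_1$ with $\len(A_1/A)\le3c$.

Let $\lambda$ be a lift of a basis vector of $\Lambda'$. By construction $\sum_j\ell_{\lambda j}z_j$ lies in $pL_1^*A_1$. Moreover, as $T_\lambda$ vanishes on $(U_1,\cB')$, there is an $f'$, congruent to $f_\lambda$ modulo $pL_1^*A_1$, with $d^3f'\equiv0\pmod p$ on $L_1$. By (P2), $d^3(f'/p)=d^3f''$ for some $f''$ which is integer-valued on $L_1$ and vanishes at $0$. By (P1), the linear part $\ell$ of $f''$ is integral on a sublattice of index at most $p$, and
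\[ f'/p=(f''-\ell)+P, \]
where $P$ is a quadratic form in $p^{-3}I_2(L)$. Pass to this sublattice, and adjoin $P+p^{-1}\sum_je_{\lambda j}z_j$ to $A_1$.

When this has been done for each of the $k$ basis vectors, we have lattices $L'$ and $A^\sharp$ with $\len(L/L')\le c+k$ and $b\le3(c+k)$. The $k$ elements $\sum_i\lambda_ip^{b_i-1}c_i$ lie in $A'^+$, so that $\beta\ge k$. Lemma \ref{move} gives $(20W^2-2W)k\le10W(c+k)$, contrary to $c<Wk$.
\end{proof}

Theorem \ref{count} now yields the following.

\begin{corollary}\label{few}
For every $g\ge0$, at most $p^{g/H}$ members of $\cM$ have rank at most $g$, and at most $p^{g/H}$ vectors $\lambda$ have $\rk_\cB T_\lambda\le g$.
\end{corollary}

\section{Reduced systems}

Consider any system of integer-valued polynomials $q_1,\ldots,q_m$ of degree at most $2$ and $f_1,\ldots,f_k$ of degree at most $3$ on a lattice. Let $B_\lambda$ and $T_\lambda$ be the reductions modulo $p$ of $\sum\lambda_jd^2q_j$ and $\sum\lambda_id^3f_i$, and let $\cB$ be the space of the $B_\lambda$. We call the system \emph{$H$-regular} if, for every $g\ge0$, each of the inequalities
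\[ \rank B_\lambda\le g,\qquad \rk_\cB T_\lambda\le g \]
has at most $p^{g/H}$ solutions $\lambda$. In that case both ranks are at least $H$ when $\lambda\ne0$. Moreover $\cB$ is $(H/2)$-stable, since a form which vanishes on $U\times U$ has rank at most $2\codim U$.

We shall find a zero of (\ref{sys}) in three steps.

\medskip
\textbf{Step 1:} A cubic exponential sum over the zeros of the $q_j$ modulo $p^3$ is small unless its trilinear form has small relative rank.

\textbf{Step 2:} A regular system is equidistributed modulo $p^3$.

\textbf{Step 3:} The system (\ref{sys}) remains regular when its derivatives are adjoined. This gives a zero modulo $p^3$ which can be lifted.

\subsection*{Step 1}

Let $G$ be the reduction of the lattice modulo $p^3$. Suppose that the $d^2q_j$ are independent modulo $p$, so that they generate a free $\Z/p^3$-module $\fB$ of symmetric bilinear forms on $G$. Since $\fB$ is an injective $\Z/p^3$-module, any homomorphism from a subgroup of $G$ to $\fB$ extends to $G$.

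For a bilinear form $\beta$ and a subgroup $J\subset G$, let $|\beta|_J$ be the length of $J$ modulo the left kernel of $\beta|_{J\times J}$. This is subadditive in $\beta$. Put $|\beta|=|\beta|_G$, and
\[ \eta=\sum_{0\ne B\in\fB}p^{-|B|/100}. \]
We assume throughout this step that $\eta\le1/100$.

For $x\in G$, write $\fB x$ for the group of linear forms $B(x,\cdot)$ and $x^\perp$ for their common kernel. Let $\iota(x)$ be the number of $B$ with $B(x,\cdot)=0$. Then $x^\perp$ has density $\iota(x)/|\fB|$, and $\E\,\iota\le1+\eta$. The \emph{mass} of a set $\Omega$ of pairs $(x,y)$ with $y\in x^\perp$ is $|\fB||\Omega|/|G|^2$. The pairs with $\iota(x)>1$ have mass at most $2\eta$.

\begin{lemma}\label{link}
Put $Z(x)=\sum_{B\ne0}p^{-|B|_{x^\perp}/8}$. Then $\E\,\iota(x)Z(x)\le2\eta$.
\end{lemma}

\begin{proof}
Fix $B\ne0$, and let $\Delta(x)=|B(G,\cdot)\cap\fB x|$. Restricting either argument of $B$ to $x^\perp$ divides the order of its image by at most $\Delta(x)$. Hence $p^{-|B|_{x^\perp}/8}\le p^{-|B|/8}\Delta(x)^{1/4}$. Now
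\[ \E\,\Delta\le\sum_{B'\in\fB}\min(1,p^{|B|-|B'|})\le(1+\eta)p^{|B|/100}. \]
The event $B'(x,\cdot)=0$ has probability $p^{-|B'|}$, and so H\"older's inequality gives
\[ \E\,\iota\Delta^{1/4}\le\sum_{B'\in\fB}p^{-3|B'|/4}(\E\,\Delta)^{1/4}\le2p^{|B|/400}. \]
It remains to sum over $B$.
\end{proof}

\begin{lemma}\label{glue}
For each $x$ with $\iota(x)=1$, let $\lambda_x$ be a homomorphism from a subgroup $J_x\subset x^\perp$ to $\fB$. For a function $\nu:G\to\fB$ put
\[ \Omega(\nu)=\{(x,y):\ \iota(x)=1,\ y\in J_x,\ \lambda_x(y)=\nu(y)\}. \]
Suppose that some $\Omega(\nu)$ has mass $\sigma>0$, where $\sigma^6\ge22\eta$. Then there is a homomorphism $\mu:G\to\fB$ for which $\Omega(\mu)$ has mass at least $(\sigma^6/4)^6$.
\end{lemma}

\begin{proof}
Put $\tau=\sigma^6/4$. Let $c(x,x')$ be $|\fB|^2$ times the density of the $y$ for which both $(x,y)$ and $(x',y)$ lie in $\Omega(\nu)$. This kernel is positive semidefinite and has mean at least $\sigma^2$. Taking the trace of its cube gives
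\[ \E\,c(x_1,x_2)c(x_1,x_3)c(x_2,x_3)\ge\sigma^6. \]
Each factor is at most the number $\iota_3$ of triples $(B_1,B_2,B_3)\in\fB^3$ with $\sum B_i(x_i,\cdot)=0$. A given relation of this kind has probability at most $p^{-\max|B_i|}$, whence $\E\,\iota_3^3\le(1+\eta)^9$. So the triples $(x_1,x_2,x_3)$ with $\iota_3>1$ contribute at most $11\eta$. We may therefore fix $x_1,x_2$ and a set $X$ of density at least $\tau$ such that, for $x_3\in X$, we have $\iota_3=1$ and all three factors are at least $\tau$.

Let $\Gamma_i\subset G\times\fB$ be the graph of $\lambda_{x_i}$, and put $\Gamma=\Gamma_1+\Gamma_2$. For $x_3\in X$, any two of the graphs have at least $\tau|G|/|\fB|^2$ common elements, while all three have at most $|G|/|\fB|^3$. Hence
\[ |\Gamma_3\cap\Gamma|\ge\tau^2|G|/|\fB|. \]
The group of $B$ with $(0,B)\in\Gamma$ is the image of $\lambda_{x_1}-\lambda_{x_2}$, and so has order at most $\tau^{-1}$. It lies in a direct summand $\fB'$ of $\fB$ of order at most $\tau^{-3}$. By the extension property there is a homomorphism $\mu:G\to\fB$ with $B-\mu(y)\in\fB'$ for all $(y,B)\in\Gamma$. Its graph meets $\Gamma_3$ in at least $\tau^5|G|/|\fB|$ elements for every $x_3\in X$.
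\end{proof}

For a trilinear form $T$ on $G$, let $\|T\|$ be the least corank of a direct summand $U\subset G$ on which
\begin{equation}\label{mult}
T(x,y,z)=\mu_1(x)(y,z)+\mu_2(y)(x,z)+\mu_3(z)(x,y)
\end{equation}
for some homomorphisms $\mu_i:U\to\fB$. The intersection of summands of coranks $c$ and $c'$ contains a summand of corank at most $c+c'$, so that $\|\cdot\|$ is subadditive.

Write $\psi(a)=\exp(2\pi ia/p^3)$, and let $V$ be the set of lattice points at which every $q_j$ vanishes modulo $p^3$. For an integer-valued polynomial $f$ of degree at most $3$ put
\[ S(f)=|\fB|\,\E\,1_V(x)\psi(f(x)), \]
the average being taken with respect to Haar measure.

\begin{lemma}\label{inverse}
There is an absolute constant $C_0\ge1$ such that if $g\ge1$, $\eta\le p^{-C_0g}$ and $|S(f)|\ge p^{-g}$, then $\|d^3f\|\le C_0g$.
\end{lemma}

\begin{proof}
We call a mass or density \emph{large} if it is at least $p^{-O(g)}$. The implied constants do not depend on $C_0$, which is chosen last. Thus sets of mass $O(\eta)$ may be discarded, and Lemma \ref{glue} applies to sets of large mass.

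Put $T=d^3f$ and $T_x=T(x,\cdot,\cdot)$. Choose $\nu(x)\in\fB$ so that $\delta(x)=|T_x-\nu(x)|_{x^\perp}$ is as small as possible. Then $|T_x-B|_{x^\perp}\ge\frac12|B-\nu(x)|_{x^\perp}$ for all $B$, and so
\begin{equation}\label{near}
\sum_{B\ne\nu(x)}p^{-|T_x-B|_{x^\perp}/2}\le Z(x).
\end{equation}
Expand $|S(f)|^2$ as an average over pairs of points $y$ and $y+x$. For $y\in V$, the condition $y+x\in V$ is either impossible or says that $y$ lies in a certain coset of $x^\perp$. Detect the condition $y\in V$ by characters. A quadratic phase with second difference $\beta$ has average of modulus at most $p^{-|\beta|_J/2}$ on a coset of $J$. Hence
\[ |S(f)|^2\le\E\,\iota(x)\sum_{B\in\fB}p^{-|T_x-B|_{x^\perp}/2}\le\E\,\iota(x)p^{-\delta(x)/2}+2\eta. \]
Let $J_x$ be the kernel of $T_x-\nu(x)$ on $x^\perp$. By Cauchy's inequality, the pairs $(x,y)$ with $y\in J_x$ have large mass. We now remove the three terms of (\ref{mult}) in turn.

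If $\iota(x)=1$ and $y\in J_x$, then
\[ T(x,y,\cdot)=\nu(x)(y,\cdot)+\lambda_x(y)(x,\cdot) \]
for a homomorphism $\lambda_x:J_x\to\fB$. By symmetry, $x$ then lies in the kernel of $T_y-\lambda_x(y)$ on $y^\perp$. It follows from (\ref{near}) and Lemma \ref{link} that $\lambda_x(y)=\nu(y)$ outside a set of mass $2\eta$. Lemma \ref{glue} supplies a homomorphism $\mu_2$ for which the form $T'=T-\mu_2(y)(x,z)$ satisfies $T'(x,y,\cdot)=\nu(x)(y,\cdot)$ on a set of large mass.

Next, if $\iota(y)=1$, the equation $T'(x,y,\cdot)=\lambda'_y(x)(y,\cdot)$ defines a homomorphism $\lambda'_y$ on the subgroup of $x\in y^\perp$ for which it is soluble. We have $\lambda_y'(x)=\nu(x)$ on a set of large mass. Lemma \ref{glue} supplies $\mu_1$ for which $T''=T'-\mu_1(x)(y,z)$ satisfies $T''(x,y,\cdot)=0$ on a set of large mass.

So for a set of $x$ of large density, $\iota(x)=1$ and the pairing $T''(x,\cdot,\cdot)$ on $x^\perp\times G$ has kernels of index $p^{O(g)}$. For $z$ in the right kernel we have $T''(x,\cdot,z)=\gamma_x(z)(x,\cdot)$, where $\gamma_x$ is a homomorphism to $\fB$. Let $\nu'(z)\in\fB$ minimise $|T''(\cdot,\cdot,z)-\nu'(z)|$. As in (\ref{near}), the pairs $(x,z)$ with $\gamma_x(z)\ne\nu'(z)$ have density at most $\eta$ in $G^2$. By Cauchy's inequality there is thus an $x_0$ such that $\gamma_x(z)=\gamma_{x_0}(z)$ for a set of pairs of large density. Extend $\gamma_{x_0}$ to a homomorphism $\mu_3$ on $G$, and put $T'''=T''-\mu_3(z)(x,y)$. Then $T'''(x,\cdot,z)=0$ for a large proportion of all pairs $(x,z)$.

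This proportion equals $\E\,\psi(T''')$. It does not decrease when the variables are restricted to a subgroup, as one sees by restricting them one at a time (compare \cite{Lov}). By Lemma \ref{slice}, $T'''$ is divisible by $p$ on a summand of corank $O(g)$. Divide by $p$ and repeat the argument twice. We find that $T'''$ vanishes on a summand of corank $O(g)$, as required.
\end{proof}

\subsection*{Step 2}

\begin{lemma}\label{equi}
There is an absolute constant $H_0$ such that an $H_0$-regular system of $m+k$ polynomials takes each value modulo $p^3$ with probability between $\frac34p^{-3(m+k)}$ and $\frac54p^{-3(m+k)}$.
\end{lemma}

\begin{proof}
On changing the constant terms, it is enough to consider the value zero. For $\chi\in(\Z/p^3)^k$ put $f_\chi=\sum\chi_if_i$ and $\|\chi\|=\|d^3f_\chi\|$. We must show that $\sum_\chi S(f_\chi)$ lies within $\frac14$ of $1$.

We first claim that $\rk_\cB T_\lambda\le16\|p^2\lambda\|$. Indeed, reduce (\ref{mult}) modulo $p$ and apply Lemma \ref{syz}. This shows that the $\mu_i$ are divisible by $p$ on a summand of at most twice the corank. Divide by $p$ and repeat. We obtain an expression (\ref{mult}) for $T_\lambda$ over $\F_p$. Since $T_\lambda$ is symmetric, two more applications of Lemma \ref{syz} give $\mu_1=\mu_2=\mu_3$, and the claim follows.

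Thus at most $p^{16g/H_0}$ elements annihilated by $p$ have $\|\chi\|\le g$. Now let $\chi$ be any element with $\|\chi\|\le g$. Once $p^{i+1}\chi$ is known, any two possibilities for $p^i\chi$ differ by an element $\chi'$ with $p\chi'=0$ and $\|\chi'\|\le2g$. The same reasoning applies to $\fB$, and so
\begin{equation}\label{levels}
\#\{\chi:\|\chi\|\le g\}\le p^{96g/H_0},\qquad \#\{B:|B|\le g\}\le p^{6g/H_0}.
\end{equation}
For non-zero elements we have $\|\chi\|\ge H_0/16$ and $|B|\ge H_0$. If $H_0$ is large, it follows that
\begin{equation}\label{tail}
\sum_{B\ne0,\ |B|\ge l}p^{-|B|/100}\le p^{-\max(l,H_0)/300}\qquad(l\ge0).
\end{equation}
In particular $|S(0)-1|\le\sum_{B\ne0}p^{-|B|/2}\le\frac18$.

Suppose now that $|S(f_\chi)|\ge p^{-g}$ with $g\ge1$, and put $l=600C_0g$. We shall write $\fB=\fB_0\oplus\fB_1$, where $|\fB_1|\le p^g$ and every non-zero $B\in\fB_0$ has $|B|\ge l$. If $l\le H_0$ we take $\fB_0=\fB$. Otherwise, fewer than $p^{l/H_0}$ non-zero members of $\cB$ have rank below $l$. By averaging, some subspace of codimension at most $\lceil l/H_0\rceil$ contains none of them, and we lift it to a summand $\fB_0$. Then $|\fB_1|\le p^{6l/H_0}\le p^g$, provided that $H_0\ge3600C_0$.

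Detect the equations belonging to $\fB_1$ by characters. This expresses $S(f_\chi)$ as a sum of $|\fB_1|$ terms of the same kind formed with $\fB_0$, whose phases all have third difference $d^3f_\chi$. One of them has modulus at least $p^{-2g}$. By (\ref{tail}) we may apply Lemma \ref{inverse} to it, and we deduce that $\|\chi\|\le2C_0g$.

If $H_0>32C_0$, it follows that $|S(f_\chi)|\le p^{-\|\chi\|/(2C_0)}$ for every $\chi\ne0$. By (\ref{levels}), these terms contribute at most
\[ \sum_{j\ge H_0/16}p^{96j/H_0-j/(2C_0)}\le\tfrac18 \]
when $H_0$ is large enough.
\end{proof}

\subsection*{Step 3}

We return to the system (\ref{sys}), and fix $H=18H_0$.

\begin{lemma}\label{zero}
Let $x_1$ be the first coordinate with respect to any basis of $L$. Then the polynomials $(\ref{sys})$ have a common zero in $L\oplus\Z_p^{2mM}$ at which $x_1$ is a unit.
\end{lemma}

\begin{proof}
After an invertible change of the $\phi_i$ over $\Z_p$, we may suppose that the defects $m_{f_i}$ are independent modulo $\cB$ for $i\le r_1$, and lie in $\cB$ for $i>r_1$. For $i>r_1$ choose integers $\nu_{ij}$ with $m_{f_i}=\sum_j\nu_{ij}B_j$, and put
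\[ \phi_i^*=\phi_i-p^{-1}\sum_j\nu_{ij}\rho_j. \]
The gradient of $\phi_i^*$ is integer-valued. Introduce a second vector $w$ of variables, and adjoin to (\ref{sys}) the polynomials
\begin{equation}\label{rows}
\widetilde m_a(w,v),\qquad \nabla\phi_i^*(v)\cdot w\quad(i>r_1),
\end{equation}
where the $\widetilde m_a$ are integral bilinear forms lifting a basis of $\cM$. We claim that the enlarged system is $(H/6)$-regular.

A combination of its quadratic members is given by a pair $(B,m)\in\cB\times\cM$, and has rank at least $\max(\rank B,\rank m)$. By Corollary \ref{few}, at most $p^{2g/H}$ such combinations have rank at most $g$.

A combination of its cubic members is given by a pair $(\lambda,\lambda')$, where $\lambda$ refers to the $\phi_i$ and $\lambda'$ to (\ref{rows}). Suppose that it has relative rank at most $g$, attained on a subspace $U'\subset E\oplus E$. Let $U$ be the space of $v$ with $(v,0)\in U'$ and $(0,v)\in U'$, which has codimension at most $2g$. Evaluating at three vectors of the shape $(v,0)$, we see that $\rk_\cB T_\lambda\le2g$. Evaluating at $(v,0)$, $(v',0)$ and $(0,w)$, we obtain
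\[ T_{\lambda'}(v,v',w)=\mu(v)(w,v')+\mu(v')(w,v)+\nu(w)(v,v') \]
on $U$, for linear maps $\mu:U\to\cM$ and $\nu:U\to\cB$. Interchange $v$ and $w$ and subtract. Since $\cM$ is closed under transposition, Lemma \ref{syz} shows that $\mu=\nu$ on a subspace of codimension at most $4g$. There $T_{\lambda'}=[\nu]$, so that $\rk_\cB T_{\lambda'}\le4g$. By Corollary \ref{few} there are at most $p^{6g/H}$ such pairs, which proves the claim.

Now set $x_1=1$ in $v$. This lowers each rank by at most $2$, so that both the original and the enlarged system remain $H_0$-regular. Let $l$ be the number of polynomials in (\ref{rows}). By Lemma \ref{equi}, if $v$ is a random zero of (\ref{sys}) modulo $p^3$ and $w$ is random, then these $l$ polynomials all vanish modulo $p$ with probability at most $\frac53p^{-l}$. Were they dependent modulo $p$ at every such $v$, as linear forms in $w$, the probability would be at least $p^{1-l}$. So they are independent at some such $v$.

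Consider the system
\[ \Phi=\big(\rho_j\ (j\le m),\ \ p\phi_i\ (i\le r_1),\ \ \phi_i^*\ (i>r_1)\big). \]
The $B_j$ and the $m_{f_i}$ with $i\le r_1$ are independent members of $\cM$. Hence the Jacobian matrix $\nabla\Phi(v)$ is integral and has full rank modulo $p$. Moreover $\Phi(v)\equiv0\pmod{p^2}$, and $p\Phi$ has integral coefficients by (P1). It follows that $p^{-2}\Phi(v+p^2y)$ has integral coefficients, and that it is congruent modulo $p$ to
\[ p^{-2}\Phi(v)+\nabla\Phi(v)y. \]
By Hensel's Lemma it has an integral zero $y$, and $v+p^2y$ is the zero we want.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Choose a basis $e_1,\ldots,e_n$ of $\Z_p^n$ such that $L$ has the basis $p^{d_1}e_1,\ldots,p^{d_n}e_n$, with $d_1\le\cdots\le d_n$. Lemma \ref{zero} gives a solution $x$ of (\ref{cong}) which is not divisible by $p^{d_1+1}$. On removing the largest power of $p$ that divides it, we obtain a primitive common zero of the $F_i$ and $G_j$ modulo $p^{N-3d_1}$. By (\ref{index}),
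\[ N-3d_1\ge N\Big(1-\frac{60W^2(r+s)}{n}\Big)-3Wn, \]
and by (\ref{nbig}) this tends to infinity with $N$. The primitive vectors in $\Z_p^n$ form a compact set, and any limit point of these approximate zeros is a non-trivial zero of the system.
\end{proof}

\end{document}
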